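\documentclass[reqno,oneside,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}[lem]{Proposition}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}

\newcommand{\kk}{\mathbf{k}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Bir}{\mathsf{Bir}}
\newcommand{\Pic}{\mathsf{Pic}}
\newcommand{\Id}{\mathrm{Id}}

\begin{document}

\title{Pencils and the non-simplicity of the Cremona group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof that the plane Cremona group is not simple, over any field. It uses only intersection numbers of pencils of curves, the Hodge index theorem, and the group law on one cubic. Small cancellation theory is replaced by two elementary lemmas.

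\medskip
\noindent{\sc R\'esum\'e.} Nous donnons une preuve courte de la non-simplicit\'e du groupe de Cremona du plan, sur un corps quelconque. Elle n'utilise que les nombres d'intersection entre pinceaux de courbes, le th\'eor\`eme de l'indice de Hodge et la loi de groupe d'une cubique. Deux lemmes \'el\'ementaires remplacent la th\'eorie de la petite simplification.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Non-simplicity}

Let $\kk$ be a field. The birational self-maps of the projective plane over $\kk$ form the Cremona group $\Bir(\PP^2_\kk)$. Our purpose is to give an elementary proof of the following result.

\begin{mainthm}
For every field $\kk$, the group $\Bir(\PP^2_\kk)$ has a normal subgroup other than $\{\Id\}$ and itself.
\end{mainthm}

The question goes back to Enriques. Cantat and Lamy settled it for algebraically closed fields \cite{CL}, and Lonjou for all fields \cite{Lo}.

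\begin{rem}
{\bf a.--} Both proofs let the Cremona group act on the infinite dimensional hyperbolic space of \cite{Ca}. Both have two substantial steps. One is to find a hyperbolic isometry whose axis does not stay close to its translates for long: an automorphism of a Coble surface in \cite{CL}, a H\'enon map in \cite{Lo}. The other is a small cancellation theorem, which is proved in \cite{CL} and is quoted from Dahmani, Guirardel and Osin \cite{DGO} in \cite{Lo}. A shorter proof of the rotating family theorem of \cite{DGO}, based on projection complexes and windmills, is given in \cite{BDD}.

\noindent{\bf b.--} The closest earlier work is that of Cantat, Guirardel and Lonjou \cite{CGL}. Using horoballs and \cite{DGO}, they show that every Halphen twist has a power that generates a proper normal subgroup. The idea of using translations along a pencil of genus one curves, in place of hyperbolic isometries, is theirs.

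\noindent{\bf c.--} Over many non-closed fields the Sarkisov program gives other proofs (see \cite{Sch} and its references). They do not apply to algebraically closed fields.
\end{rem}

\subsection{An explicit transformation}

The argument is effective, with constants that do not depend on the field. Consider the birational map
\begin{equation}\label{eq:g}
g(x,y)=\Bigl(-x-\frac1y,\ -y-\Bigl(x+\frac1y\Bigr)^{2}\Bigr),
\end{equation}
which preserves the polynomial $u=x^2y+y^2+x$.

\begin{thmA}
Over any field $\kk$, the map $g$ has infinite order. If $n\geq 30$, every element $h\neq\Id$ of the normal subgroup of $\Bir(\PP^2_\kk)$ generated by $g^{2n}$ satisfies $\deg(h)\geq (n-14)^2$. In particular, $g^{60}$ generates a proper normal subgroup.
\end{thmA}

\subsection{Intersection spaces}\label{par:defs}

We shall let the Cremona group act on the set of pencils of plane curves. Only two properties of this set matter. An {\bf intersection space} is a set $\cP$ with a symmetric, integer valued function $(a,b)\mapsto a\cdot b$ such that
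\begin{itemize}
\item[(I1)] $a\cdot a=0$, and $a\cdot b\geq 1$ if $a\neq b$;
\item[(I2)] for each $c\in\cP$, the following formula defines a distance on $\cP\setminus\{c\}$:
\[
d_c(a,b)=\sqrt{\frac{a\cdot b}{(a\cdot c)(b\cdot c)}}.
\]
\end{itemize}
A familiar example is $\PP^1(\Q)$, with $\frac pq\cdot\frac{p'}{q'}=(pq'-p'q)^2$ for reduced fractions. There $d_\infty$ is the usual distance on $\Q$.

Let $G$ be a group that acts on $\cP$ and preserves the numbers $a\cdot b$. Following Clay, Mangahas and Margalit \cite{CMM}, we call a family $(R_c)_{c\in\cP}$ of subgroups of $G$ {\bf $n$-spinning} if
\begin{itemize}
\item[(S1)] $R_c$ fixes $c$, and $hR_ch^{-1}=R_{hc}$ for all $h\in G$;
\item[(S2)] $d_c(a,ra)\geq n$ for all $a\neq c$ and all $r\in R_c\setminus\{\Id\}$.
\end{itemize}
Some of the $R_c$ may be trivial. By (S1), the subgroup that they generate is normal in $G$.

\begin{thmB}
Let $N$ be the subgroup generated by an $n$-spinning family, with $n\geq 30$. If $h\in N$ and $a\in\cP$ satisfy $ha\neq a$, then $a\cdot ha\geq (n-14)^2$.
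\end{thmB}

\begin{rem}
{\bf a.--} Statements of this kind belong to the theory of Gromov's rotating families. Our Lemma~\ref{lem:shortcut} is a Greendlinger lemma. Versions of it appear in \cite{DGO,DHS,CM}, where they rest on the construction of windmills. To our knowledge, its direct proof by induction on the number of rotations is new, and it is the main simplification offered here.

\noindent{\bf b.--} The formula for $d_c$ is the classical one for distances on a horosphere (compare the $h$-lengths of Penner \cite{Pe}). Identity \eqref{eq:swap} below is an exact form of Behrstock's inequality \cite{Be}. The clusters of \S\ref{par:clusters} adapt an idea of Bestvina, Bromberg, Fujiwara and Sisto \cite{BBFS}: one turns a coarse equality into a true one, so that constants do not deteriorate in an induction.

\noindent{\bf c.--} We do not reprove the results of \cite{CL} on general or tight transformations, nor the freeness and SQ-universality statements of \cite{DGO}.
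\end{rem}

\subsection{Plan of the paper}

Section~\ref{sec:spin} proves Theorem~B from the definitions. Section~\ref{sec:pencils} shows that pencils form an intersection space, and Section~\ref{sec:cubic} constructs a spinning family and completes the proof of the Main Theorem. Section~\ref{sec:comp} adds what is needed for Theorem~A. We use no result from the papers cited above, only standard facts on surfaces \cite[Chapter~V]{Ha} and on elliptic curves \cite[Chapter~III]{Si}.

\part{Intersection Spaces and Normal Subgroups}

\section{Spinning families}\label{sec:spin}

We keep the notation and the hypotheses of Theorem~B. The definition of $d_c$ gives
\begin{align}
a\cdot b&=d_c(a,b)^2\,(a\cdot c)(c\cdot b) &&\text{if } a,b\neq c,\label{eq:factor}\\
d_c(a,b)\,d_b(a,c)&=\frac{1}{b\cdot c}\leq 1 &&\text{if $a,b,c$ are distinct.}\label{eq:swap}
\end{align}

\subsection{Clusters}\label{par:clusters}

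Fix $c\in\cP$. Make $\cP\setminus\{c\}$ into a graph by joining two distinct points $a$ and $b$ when $d_b(a,c)\geq 6$ or $d_a(b,c)\geq 6$. The connected components of this graph are the {\bf clusters} seen from $c$. We write $a\sim_c b$ when $a$ and $b$ lie in the same cluster.

\begin{lem}[Clusters are small]\label{lem:cluster}
If $a\sim_c b$, then $d_c(a,b)\leq 1$.
\end{lem}

\begin{proof}
Put $\rho(a)=\frac{1}{6(a\cdot c)}\leq \frac16$. By (I1) and \eqref{eq:swap},
\begin{itemize}
\item[(i)] $d_c(a,b)^2\geq 36\,\rho(a)\rho(b)$ if $a\neq b$;
\item[(ii)] $d_c(a,b)\leq\max\{\rho(a),\rho(b)\}$ if $a$ and $b$ are joined.
\end{itemize}
Let $S$ be a finite connected set of vertices, and let $b$ maximize $\rho$ on $S$. We show by induction on $|S|$ that $S$ lies within distance $2\rho(b)$ of $b$. The lemma follows, because $4\rho(b)\leq 1$.

Let $S'$ be a component of $S\setminus\{b\}$, and let $b'$ maximize $\rho$ on $S'$. By induction, $S'$ lies within $2\rho(b')$ of $b'$. It contains a neighbor of $b$, which is within $\rho(b)$ of $b$ by (ii). Hence $d_c(b,b')\leq\rho(b)+2\rho(b')\leq 3\rho(b)$, and (i) gives $4\rho(b')\leq\rho(b)$. So every point of $S'$ is within $\rho(b)+4\rho(b')\leq 2\rho(b)$ of $b$.
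\end{proof}

Write $x\approx_c y$ if there are $x'\sim_c x$ and $y'\sim_c y$ with $d_c(x',y')\leq 12$. This symmetric relation depends only on the clusters of $x$ and $y$, and Lemma~\ref{lem:cluster} gives
\begin{equation}\label{eq:close}
d_c(x,y)\leq 12\ \Longrightarrow\ x\approx_c y\ \Longrightarrow\ d_c(x,y)\leq 14 .
\end{equation}
Every $h\in G$ carries $d_c$, $\sim_c$, $\approx_c$ to $d_{hc}$, $\sim_{hc}$, $\approx_{hc}$.

\subsection{Shortcuts}

Call the elements of the groups $R_c$ {\bf rotations}. If $x$ and $z$ lie in the same $N$-orbit, let $\ell(x,z)$ be the least number of rotations whose product maps $z$ to $x$. This is a distance on each $N$-orbit, and $\ell(hx,hz)=\ell(x,z)$ for all $h\in G$ by (S1).

A {\bf shortcut} for $(x,z)$ is a pair $(c,r)$ with $r\in R_c$ and
\[
\ell(x,rz)=\ell(x,z)-1 .
\]
Shortcuts exist as soon as $x\neq z$. Since $\ell(x,rz)=\ell(r^{-1}x,z)$, the rotation $r$ moves both $x$ and $z$, so that $c\notin\{x,z,rz\}$. This remark ensures that all the distances written below are defined. The {\bf cost} of the shortcut is the integer $x\cdot rz\geq 0$, and the shortcut is {\bf good} if $x\approx_c rz$. For a good shortcut, (S2) and \eqref{eq:close} give
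\begin{equation}\label{eq:wide}
d_c(x,z)\geq d_c(z,rz)-d_c(x,rz)\geq n-14\geq 16 .
\end{equation}

These notions are $G$-invariant. They are also symmetric: $(c,r)\mapsto(c,r^{-1})$ is a bijection from the shortcuts for $(x,z)$ to those for $(z,x)$, and it preserves cost and goodness.

\begin{lem}[Good shortcuts exist]\label{lem:shortcut}
Every pair $(x,z)$ of distinct points of an $N$-orbit has a good shortcut.
\end{lem}

\begin{proof}
We use induction on $m=\ell(x,z)$. Choose a shortcut $(c,r)$ of least cost, and put $y=rz$. If $d_c(x,y)\leq 12$, this shortcut is good. This covers the case $m=1$, in which $y=x$.

Assume now that $d_c(x,y)>12$. By induction, $(x,y)$ has a good shortcut $(b,s)$. Then $\ell(x,srz)=m-2$, so $sr$ is not a rotation, and therefore $b\neq c$.

\medskip
{\sl A reduction.--} By the triangle inequality, $d_c(b,y)\geq 6$ or $d_c(b,x)\geq 6$. We may assume that
\begin{equation}\label{eq:order}
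d_c(b,y)\geq 6 .
\end{equation}
Indeed, by symmetry and invariance it is equivalent to prove the lemma for the pair $(rz,rx)=(y,rx)$. For this pair, $(c,r^{-1})$ is a shortcut of least cost. It leads to the pair $(y,x)$, for which $(b,s^{-1})$ is a good shortcut. This replacement keeps $b$ and $c$, and exchanges $x$ and $y$.

\medskip
{\sl A second shortcut.--} The rotation $srs^{-1}$ maps $sz$ to $sy$, so $\ell(x,sz)\leq m-1$. Thus $(b,s)$ is also a shortcut for $(x,z)$. We claim that it is good.

By \eqref{eq:order} we have $y\sim_b c$, hence $sy\sim_b sc$. Since $x\approx_b sy$, we obtain
\begin{equation}\label{eq:xsc}
x\approx_b sc .
\end{equation}
It is enough to prove that $d_c(b,z)\geq 6$. For then $z\sim_b c$, hence $sz\sim_b sc$, and \eqref{eq:xsc} gives $x\approx_b sz$.

\medskip
{\sl Comparison of costs.--} Apply \eqref{eq:factor} at $b$ and then at $c$. As $b\cdot sz=b\cdot z$ and $c\cdot y=c\cdot z$, the costs of our two shortcuts are
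\begin{align*}
x\cdot y&=d_b(x,y)^2\,d_c(b,y)^2\,(x\cdot b)(b\cdot c)(c\cdot z),\\
x\cdot sz&=d_b(x,sz)^2\,d_c(b,z)^2\,(x\cdot b)(b\cdot c)(c\cdot z).
\end{align*}
The first one is minimal, so
\[
d_b(x,y)\,d_c(b,y)\leq d_b(x,sz)\,d_c(b,z).
\]
On the left, $d_b(x,y)\geq 16$ by \eqref{eq:wide}, and $d_c(b,y)\geq 6$. On the right, \eqref{eq:xsc} and \eqref{eq:close} give
\[
d_b(x,sz)\leq d_b(x,sc)+d_b(sc,sz)\leq 14+d_b(c,z).
\]
With \eqref{eq:swap} we get $96\leq 14\,d_c(b,z)+1$. Hence $d_c(b,z)\geq 6$, as required.
\end{proof}

\begin{proof}[Proof of Theorem B]
Let $(c,r)$ be a good shortcut for $(a,ha)$. By \eqref{eq:factor}, (I1) and \eqref{eq:wide}, we have $a\cdot ha\geq d_c(a,ha)^2\geq(n-14)^2$.
\end{proof}

\part{Pencils and the Cremona Group}

\section{The space of pencils}\label{sec:pencils}

From now on $\kk$ is algebraically closed, of any characteristic; other fields are treated in \S\ref{par:proof}. The group $G=\Bir(\PP^2_\kk)$ acts on the field $K=\kk(x,y)$ by $h(f)=f\circ h^{-1}$.

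A {\bf pencil} is a subfield $a=\kk(f)$, with $f\in K\setminus\kk$, which is algebraically closed in $K$. Let $\cP$ be the set of pencils. If $a=\kk(f)$ and $b=\kk(f')$ are distinct pencils, then $f$ and $f'$ are algebraically independent, and we set
\[
a\cdot b=[K:\kk(f,f')].
\]
We also set $a\cdot a=0$. The group $G$ acts on $\cP$ and preserves these numbers.

Given finitely many pencils $a=\kk(f)$, one can blow up the plane until all the functions $f$ become morphisms $Y\to\PP^1$. Let $[a]\in\Pic(Y)$ be the class of a fiber of $f$. Then
\[
[a]\cdot[b]=a\cdot b,
\]
because both sides vanish for $a=b$, and both equal the degree of the morphism $(f,f')\colon Y\to\PP^1\times\PP^1$ for $a\neq b$.

\begin{pro}\label{pro:space}
The set $\cP$ of pencils is an intersection space.
\end{pro}

\begin{proof}
Only the triangle inequality needs a proof. Choose $Y$ as above for the four pencils involved. The Hodge index theorem \cite[V.1.9]{Ha} says that the intersection form on $\Pic(Y)\otimes\R$ is non-degenerate with exactly one positive eigenvalue. It is therefore negative semi-definite on the orthogonal complement of the non-zero isotropic vector $[c]$. So $\|v\|=\sqrt{-v^2/2}$ is a seminorm on $[c]^\perp$, and
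\[
d_c(a,b)=\left\|\frac{[a]}{a\cdot c}-\frac{[b]}{b\cdot c}\right\|.\qedhere
\]
\end{proof}

\section{A pencil of cubics}\label{sec:cubic}

\subsection{Translations}

The level curves of $u=x^2y+y^2+x$ are the cubics
\[
C_t\colon\quad x^2y+y^2z+xz^2=tz^3 .
\]
Each of them meets the line $z=0$ only at $O=[0:1:0]$ and $P=[1:0:0]$. It is smooth at both points, since the derivative of its equation with respect to $z$ at $O$, and with respect to $y$ at $P$, equals $1$.

Let $E$ be the generic member, defined over $\kk(t)$. The critical points of $u$ satisfy $2xy+1=x^2+2y=0$. These equations imply $x^3=1$, so all their solutions have coordinates in $\kk$, and none lies on $E$. Thus $E$ is a smooth cubic; we take $O$ as its origin.

Identify $t$ with $u$. The coordinate ring $A$ of $E\setminus\{O,P\}$ is then obtained from $\kk[x,y]$ by inverting the non-zero elements of $\kk[u]$, and the function field of $E$ is $K$. As $E$ is geometrically integral,
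\[
c=\kk(u)
\]
is a pencil. The translations of $E$ by its $\kk(u)$-rational points form an abelian subgroup $T$ of $G$.

\begin{lem}\label{lem:T}
The translation by $P$ has infinite order, and $T$ is a normal subgroup of the stabilizer of $c$ in $G$.
\end{lem}

\begin{proof}
For $\lambda\in\kk$, the polynomial $u-\lambda=y^2+x^2y+(x-\lambda)$ is irreducible, since no two elements of $\kk[x]$ have sum $x^2$ and product $x-\lambda$. By unique factorization in $\kk[x,y]$, all units of $A$ lie in $\kk(u)$. A function on $E$ with divisor $m(P-O)$ is a unit of $A$, so it is constant and $m=0$. Hence $P$ is not a torsion point.

Every $\kk(u)$-automorphism of the curve $E$ has the form $Q\mapsto\varphi(Q)+Q_0$, where $\varphi$ is a group automorphism. If $\varphi\neq\Id$, then $\varphi-\Id$ is surjective, and there is a geometric fixed point. Thus $T\setminus\{\Id\}$ is the set of $\kk(u)$-automorphisms of $E$ whose fixed point scheme is empty. An element of $G$ that preserves the subfield $\kk(u)$ induces an automorphism of the scheme $E$, and conjugation by it preserves this set.
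\end{proof}

\subsection{The elliptic surface}\label{par:X}

Let $X$ be the blow-up of the base points of the cubics $C_t$, including the infinitely near ones, and let $F\in\Pic(X)$ be the class of a fiber of $u\colon X\to\PP^1$. The $C_t$ are smooth at $O$ and $P$, so all base points have multiplicity one. Hence $F=-K_X$.

The following fact is classical; we recall the argument.

\begin{lem}
The group $T$ acts on $X$ by automorphisms.
\end{lem}

\begin{proof}
Write $\tau\in T$ as $\sigma\circ\pi^{-1}$, where $\pi,\sigma\colon Y\to X$ are compositions of blow-ups. From $u\circ\tau=u$ we get $\pi^*K_X=\sigma^*K_X$. So the effective divisors $K_Y-\pi^*K_X$ and $K_Y-\sigma^*K_X$ have the same class. Their supports are the exceptional loci of $\pi$ and of $\sigma$. Intersecting them with the pullback by $\sigma$ of an ample class, we see that $\sigma$ contracts every curve that $\pi$ contracts. Hence $\tau$ is a morphism, and the same holds for $\tau^{-1}$.
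\end{proof}

The point $O\in E$ defines a section $S\subset X$. We have $S\cdot F=1$, and $S^2=-1$ by adjunction. By the Hodge index theorem,
\[
\Lambda=F^\perp/\Z F,\qquad\text{where } F^\perp\subset\Pic(X),
\]
is a negative definite lattice, so its isometry group is finite. We fix an integer $e\geq 1$ such that $\tau^e$ acts trivially on $\Lambda$ for all $\tau\in T$.

\begin{pro}\label{pro:spin}
Let $\tau\in T$ and $n\geq 1$, and assume that $r=\tau^{en}$ is not the identity. Then $d_c(a,ra)\geq n$ for every pencil $a\neq c$.
\end{pro}

\begin{proof}
Put $\psi=\tau^e$ and $v=\psi S-S\in F^\perp$. Since $\psi$ is a non-trivial translation, the sections $S$ and $\psi S$ are distinct, and
\[
v^2=-2-2\,S\cdot\psi S\leq-2 .
\]
Modulo $\Z F$, the map $\psi$ fixes every element of $F^\perp$. Hence $rS-S=\sum_{i=0}^{n-1}\psi^iv\equiv nv$.

Let $\pi\colon Y\to X$ be a composition of blow-ups on which $a=\kk(f)$ and $ra$ are given by morphisms. Then $D=\pi_*[a]$ is the class of the polar divisor of $f$ on $X$, and $\pi_*[ra]=rD$. Put $m=a\cdot c=D\cdot F$. As $D-mS\in F^\perp$, we have
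\[
rD-D\equiv m(rS-S)\equiv mn\,v \pmod{\Z F}.
\]
Every class $w$ on $Y$ satisfies $w^2\leq(\pi_*w)^2$, because $\Pic(Y)$ is the orthogonal sum of $\pi^*\Pic(X)$ and the negative definite lattice $\ker\pi_*$. For $w=[ra]-[a]$ this reads
\[
-2\,(a\cdot ra)\leq(rD-D)^2=m^2n^2v^2\leq-2m^2n^2 .
\]
Since $a\cdot c=ra\cdot c=m$, we conclude that $d_c(a,ra)\geq n$.
\end{proof}

\subsection{Proof of the Main Theorem}\label{par:proof}

Fix $n\geq 30$ and put $R_c=\{\tau^{en}\,;\,\tau\in T\}$. By Lemma~\ref{lem:T}, this is a normal subgroup of the stabilizer of $c$. We can therefore define $R_{hc}=hR_ch^{-1}$ for $h\in G$. We put $R_a=\{\Id\}$ if $a$ is not in the orbit of $c$. This family is $n$-spinning by Proposition~\ref{pro:spin}. Let $N$ be the normal subgroup of $G$ that it generates.

By Lemma~\ref{lem:T}, $N$ contains a non-trivial power of the translation by $P$. By Theorem~B, it does not contain the involution $(x,y)\mapsto(y,x)$, because $\kk(x)\cdot\kk(y)=1$. So $G$ is not simple.

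Both maps are defined over the prime field. Hence, if $\kk_0$ is any field and $\kk$ is its algebraic closure, $N\cap\Bir(\PP^2_{\kk_0})$ is a non-trivial proper normal subgroup of $\Bir(\PP^2_{\kk_0})$. \qed

\section{Complements}\label{sec:comp}

We now prove Theorem~A. It suffices to do so when $\kk$ is algebraically closed. We check in turn that $g$ is the translation by $P$, that one can take $e=2$, and that the non-trivial elements of $N$ have degree at least $(n-14)^2$.

\subsection{The translation by $P$}

The functions $x$ and $y$ on $E$ have polar divisors $O+P$ and $2O$. The involutions of these two double covers are
\[
\iota_1(x,y)=(x,-y-x^2)\quad\text{and}\quad\iota_2(x,y)=(-x-1/y,\,y).
\]
In terms of the group law, $\iota_1(Q)=P-Q$ and $\iota_2(Q)=-Q$. So the translation by $P$ is $\iota_1\circ\iota_2$, which is the map $g$ of \eqref{eq:g}.

\subsection{The exponent}

For $t\in\kk$, the fiber of $X$ over $t$ is the strict transform of $C_t$, and it is irreducible. The line $z=0$ cuts out $2O+P$ on $C_t$, so there are six base points over $O$ and three over $P$. The fiber over $\infty$ consists of a chain of five exceptional curves over $O$, a chain of two over $P$, and the line $z=0$. This line joins the second curve of the former chain to the first curve of the latter. The dual graph is thus a tree with three arms of lengths $1,3,3$, and it has two automorphisms.

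Let $V\subset\Lambda\otimes\Q$ be spanned by the components of the fibers, and let $\tau\in T$. By the above, $\tau^2$ is the identity on $V$. Restriction to $E$ embeds $(\Lambda\otimes\Q)/V$ in $\Pic^0(E)\otimes\Q$, on which translations act trivially. So the action of $\tau^2$ on $\Lambda$ is unipotent and of finite order, hence trivial. We may take $e=2$, and then $N$ contains the normal subgroup generated by $g^{2n}$.

\subsection{Degrees}

Let $h\in N\setminus\{\Id\}$. Choose a point $q$ at which $h$ is a local isomorphism and $h(q)\neq q$, and a line $\Delta$ through $q$ that avoids $h(q)$. The image of $\Delta$ is an irreducible curve $\Delta'\neq\Delta$. Let $a=\kk(f)$ be the pencil of lines through a point of $\Delta\setminus\Delta'$. Then $f\circ h^{-1}$ is constant on $\Delta'$ and $f$ is not. Hence $ha\neq a$, and $a\cdot ha\geq(n-14)^2$ by Theorem~B.

Let $\pi\colon Y\to\PP^2$ be a composition of blow-ups on which $a$, $ha$ and $h^{-1}\circ\pi$ are given by morphisms. Let $H$ and $H'$ be the pullbacks of the class of a line by $\pi$ and by $h^{-1}\circ\pi$. The classes $H-[a]$ and $H'-[ha]$ are effective, while $[ha]$ and $H$ are nef. Therefore
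\[
(n-14)^2\leq[a]\cdot[ha]\leq H\cdot[ha]\leq H\cdot H'=\deg(h).
\]
This proves Theorem~A. \qed

\end{document}
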